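\documentclass[12pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[pdfborder={0 0 0}]{hyperref}

\def\RR{{\mathbb R}}
\def\HH{{\mathbb H}}
\def\BB{{\mathbb B}}
\def\A{{\mathcal A}}
\def\K{{\mathcal K}}
\def\M{{\mathcal M}}
\def\N{{\mathcal N}}
\def\Hil{{\mathcal H}}
\def\fC{{\mathfrak C}}
\def\fV{{\mathfrak V}}
\def\fh{{\mathfrak h}}
\def\tx{{\mathbf x}}
\def\ty{{\mathbf y}}
\def\tq{{\mathbf q}}
\def\tb{{\mathbf b}}
\def\sz{{\mathsf z}}
\def\Ad{{\mathrm{Ad}\,}}
\def\supp{{\mathrm{supp}\,}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Modular operator for locally generated null cut algebras\\ and an emergent space dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

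\begin{document}
\maketitle

\begin{abstract}
We determine the vacuum modular operator of the algebra generated by the local observables in the causal completion of a null cut, for every Haag-Kastler net with the Bisognano-Wichmann property in at least three spacetime dimensions. The net may be interacting, and no form of duality is assumed. The modular Hamiltonian is an integral over a half-space with one dimension more than the transverse plane, and in general it is not linear in the cut. It follows that all inclusions of null cut algebras are half-sided modular.

The extent $L$ of the additional dimension is an invariant of the net. Linearity, the Markov property and (given PCT covariance) duality for null cuts are each equivalent to $L=0$, which follows from local primitive causality. For generalized free fields, $L$ is the exponential type of the mass distribution and takes every value in $[0,\infty]$. We also treat the horizon of de Sitter space.
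\end{abstract}

\tableofcontents

\section{Introduction}\label{intro}

Apart from wedges \cite{BW76}, there are very few regions whose vacuum modular operator is known in a general quantum field theory. Null cuts are the natural next candidates, and they underlie the modular approach to the averaged and the quantum null energy conditions (ANEC and QNEC) \cite{FLPW16,CF20,HL25}. A null cut $N_C$ is the part $x_+>C(\tx)$ of the null plane $x_-=0$ in $\RR^{D+1}$, where $\tx\in\RR^{D-1}$ is the transverse coordinate. For $C=0$, its causal completion $N_C''$ is a wedge $W$. On physical grounds, Casini, Test\'e and Torroba \cite{CTT17} obtained
\begin{align}\label{eq:ctt}
 \log\Delta_{\A(N_C'')}=\log\Delta_{\A(W)}+2\pi\int d\tx\; C(\tx)\int dx_+\,T_{++}(x_+,0,\tx).
\end{align}
The last term is linear in $C$, and this is the source of the Markov property of the vacuum. They also derived the geometric action of the modular groups, according to which $\A(N_{C_2}'')\subset\A(N_{C_1}'')$ is a half-sided modular inclusion (HSMI) whenever $C_1\le C_2$. Their discussion takes for granted that complementary cuts give algebras which are commutants of each other.

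Morinelli, Tanimoto and Wegener \cite{MTW22} proved a precise version of \eqref{eq:ctt}, together with duality and the HSMI property, for the free scalar field. They restrict the field to the null plane and decompose it into $U(1)$-currents, one on each lightlike fibre. Interacting theories need not have observables on the null plane (cf.\ \cite{BCFM15}), and the HSMI property for them was left open in \cite{MTW22}. It is immediate only in special cases, for instance when one of the cuts is affine. Borchers \cite{Bor97} studied the lattice of half-sided modular subalgebras and asked whether the generators of those which arise in quantum field theory must commute. Koot \cite{Koo25} showed that two nested half-sided modular subspaces of a standard subspace need not form a HSMI, so some geometric input is needed. Recent work on the QNEC still treats the modular structure of general cuts as additional input, see e.g.\ \cite[Section 2.2]{KR26}.

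We solve the problem for every net with the Bisognano-Wichmann property. Throughout, $\A(N_C'')$ is the algebra generated by the observables in the double cones inside $N_C''$. We do not enlarge it, and we do not assume that it satisfies duality. The answer differs from \eqref{eq:ctt}. There is a measure $P$ on the \emph{half-space} $\RR^{D-1}\times[0,\infty)$, whose values are commuting positive operators, such that (Theorem \ref{th:cuts})
\begin{align}\label{eq:intro}
 \log\Delta_{\A(N_C'')}=\log\Delta_{\A(W)}+2\pi\int_{\RR^{D-1}\times[0,\infty)}\hat C(\tx,z)\,P(d\tx,dz),
\end{align}
where
\begin{align}\label{eq:variance}
 \hat C(\tx,z)=\sup\left\{\int C\,d\nu:\ \nu\text{ a probability measure with mean }\tx\text{ and variance}\le z^2\right\}.
\end{align}
This holds for continuous $C$ of subquadratic growth. With one further term, it holds for all continuous $C$ such that $N_C''$ is neither empty nor the whole spacetime. The function $\hat C$ does not depend on the model. Its graph is the cut determined by the causal future of $N_C''$ in a Minkowski space with an additional space coordinate $z$. As a consequence, \emph{every inclusion of null cut algebras is a HSMI}, and all the generators commute.

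Let $L\in[0,\infty]$ be the extent of the support of $P$ in the $z$-direction. We call it the depth of the net. For additive nets, the support is the whole slab $0\le z\le L$ (Proposition \ref{pr:slab}). The right-hand side of \eqref{eq:intro} is affine in $C$ if and only if $L=0$, and this happens if and only if $\A(W)$ is generated by the observables in the upper half of the wedge. The same condition is equivalent to the Markov property and, for PCT covariant nets, to duality for a single non-affine cut (Theorem \ref{th:duality}). In particular, local primitive causality implies all of these properties. They can fail even with a mass gap: we compute $P$ for all scalar generalized free fields and find every value of $L$ (Theorem \ref{th:gff}). The free field of \cite{MTW22} is the case of a single mass.

The proof starts from the fact that light cones meet the null plane in paraboloids, and these span a finite-dimensional space of functions. The affine functions in this space correspond to Poincar\'e generators. We show that the one remaining function corresponds to a half-sided generator which commutes with them. Commuting half-sided generators span a vector lattice, and the half-space is the joint spectrum of our generators in this lattice. This part of the argument builds on the order-theoretic point of view of \cite{Dav96,Bor97}, and the use of HSMIs for null cuts goes back to \cite[Section 6]{CTT17}.

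For generalized free fields, both the additional dimension and the failure of primitive causality and duality are familiar \cite{HS62,DR03,BCM22,LL22}. Our terminology follows Gesteau and Liu \cite{GL24}, who introduced a causal depth parameter for such fields and related it to the exponential type. The point of \eqref{eq:intro} is that this geometry describes the null cut algebras of an arbitrary net exactly.

Section \ref{preliminaries} contains the setting and the results on commuting half-sided generators. In Section \ref{cones} we study light cones on the null plane and construct $P$, and in Section \ref{modular} we compute the modular operators. Section \ref{depth} deals with the depth, duality, generalized free fields and the QNEC, and Section \ref{desitter} with de Sitter space. Section \ref{concluding} lists what remains open. The functional calculus that we use is proved in Appendix \ref{appendix}.

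\section{Preliminaries}\label{preliminaries}

\subsection{Nets of von Neumann algebras}

Let $D\ge2$. On $\RR^{D+1}$ we use the coordinates $x=(x_+,x_-,\tx)$ with $x_\pm=(x_0\pm x_1)/\sqrt2$, so that $x^2=2x_+x_--|\tx|^2$. The open forward light cone is $V_+$. For a set $S$, we denote by $S'$ the interior of the set of points spacelike to $S$. We put
\[
 W=\{x_+>0,\ x_-<0\},\qquad \Lambda(t)x=(e^tx_+,e^{-t}x_-,\tx),\qquad jx=(-x_+,-x_-,\tx).
\]
A net assigns a von Neumann algebra $\A(O)$ on a Hilbert space $\Hil$ to each open double cone $O$. For an open set $G$, we let $\A(G)=\bigvee_{O\subset G}\A(O)$. We assume the properties listed for the free field in \cite[Section 2.3]{MTW22}.
\begin{enumerate}[{(HK}1{)}]
 \item \textbf{Isotony.} $\A(O)$ increases with $O$.
 \item \textbf{Locality.} Spacelike separated double cones have commuting algebras.
 \item \textbf{Covariance.} There is a continuous unitary representation $U$ of the proper orthochronous Poincar\'e group with $\Ad U(g)(\A(O))=\A(gO)$.
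 \item \textbf{Positive energy.} The translations act non-trivially and have spectrum in $\overline{V_+}$.
 \item \textbf{Vacuum.} There is a $U$-invariant unit vector $\Omega$, cyclic for every $\A(O)$.
 \item \textbf{Bisognano-Wichmann property.} The modular operator $\Delta$ of $(\A(W),\Omega)$ satisfies $\Delta^{-it}=U(\Lambda(2\pi t))$.
\end{enumerate}
Two further properties are used only where we say so. The net is \textbf{PCT covariant} if the modular conjugation $J$ of $\A(W)$ satisfies $J\A(O)J=\A(jO)$. It is \textbf{additive} if $\A(\bigcup_iG_i)=\bigvee_i\A(G_i)$ for all families of open sets.

\subsection{Half-sided modular inclusions}

Let $\M$ be a von Neumann algebra with a cyclic and separating vector $\Omega$ and modular objects $\Delta,J$. We write $H(\M)=\overline{\M_{\rm sa}\Omega}$. An inclusion $\N\subset\M$ is a \textbf{HSMI} if $\Omega$ is cyclic for $\N$ and $\Ad\Delta^{-it}(\N)\subset\N$ for $t\ge0$.

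Self-adjoint operators are said to commute if their spectral projections do. Sums, products and inequalities of commuting operators are understood through the joint functional calculus. We call a self-adjoint operator $A$ \textbf{scaling} if $A\Omega=0$ and $\Delta^{-it}A\Delta^{it}=e^{2\pi t}A$, and we then put
\[
 \M_A=\Ad e^{iA}(\M).
\]
The modular group of $(\M_A,\Omega)$ is $e^{iA}\Delta^{it}e^{-iA}$, so
\begin{align}\label{eq:modA}
 \Delta_{\M_A}^{it}=e^{i(1-e^{-2\pi t})A}\Delta^{it},\qquad \log\Delta_{\M_A}=\log\Delta+2\pi A.
\end{align}
In particular, $\M_A$ determines $A$. The last sum, and similar sums below, denote closures. The sum is essentially self-adjoint, because its domain contains the G\aa rding domain of the translation-dilation group generated by $e^{isA}$ and $\Delta^{it}$.

Let $\fC$ be the set of \textbf{half-sided generators}. These are the positive self-adjoint $A$ with $A\Omega=0$ and $\Ad e^{isA}(\M)\subset\M$ for $s\ge0$. We need three known facts.

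\begin{theorem}\label{th:known}
\begin{enumerate}[(a)]
 \item {\rm\cite{Bor92}} Every $A\in\fC$ is scaling and satisfies $JAJ=A$.
 \item {\rm\cite{Wie93,AZ05}} If $\N\subset\M$ is a HSMI, then $\N=\M_A$ for some $A\in\fC$.
 \item {\rm\cite[Theorem 3.2]{BGL02}} Let $A$ be scaling with $JAJ=A$. Then $e^{isA}H(\M)\subset H(\M)$ for all $s\ge0$ if and only if $A\ge0$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lm:commute}
Let $A,B$ be scaling, and suppose that $\N=\Ad(e^{iA}e^{iB})(\M)\subset\M$ is a HSMI. Then $A$ and $B$ commute and $A+B\in\fC$.
\end{lemma}
\begin{proof}
Write $\N=\M_S$ with $S\in\fC$, and let $r=e^{-2\pi t}$. Computing $\Delta_\N^{it}\Delta^{-it}$ in two ways gives
\[
 e^{i(1-r)S}=e^{iA}e^{iB}e^{-irB}e^{-irA}.
\]
As $r\to0$ we get $e^{iS}=e^{iA}e^{iB}$. Conjugation by the modular group yields $e^{isS}=e^{isA}e^{isB}$ for all $s>0$. The group law for the left-hand side then gives $e^{isB}e^{is'A}=e^{is'A}e^{isB}$ for $s,s'>0$. Hence $A$ and $B$ commute, and $A+B=S$.
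\end{proof}

\subsection{Commuting half-sided generators}\label{sec:lattice}

By Zorn's lemma, any commuting subset of $\fC$ lies in a maximal one, say $\fV_+$. Maximality implies that $\fV_+$ is a convex cone. Thus $\fV=\fV_+-\fV_+$ is a real vector space of commuting scaling operators, which we order by operator inequality.

\begin{proposition}\label{pr:lattice}
\begin{enumerate}[(a)]
 \item For $A,B\in\fV$, we have $\M_B\subset\M_A$ if and only if $A\le B$. In this case the inclusion is a HSMI. The positive elements of $\fV$ are those of $\fV_+$.
 \item Every non-empty family $\{A_i\}$ which is bounded below in $\fV$ has an infimum $A$ in $\fV$, and $\M_A=\bigvee_i\M_{A_i}$. Thus $\fV$ is a Dedekind complete vector lattice.
\end{enumerate}
\end{proposition}
\begin{proof}
Adding a fixed element of $\fV$ to all the operators conjugates all the algebras by one unitary fixing $\Omega$. We use this in both parts.

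(a) We may assume $A,B\in\fV_+$, so that $\M_A,\M_B\subset\M$. The inclusion $H(\M_B)\subset H(\M_A)$ means that $e^{is(B-A)}H(\M)\subset H(\M)$ for $s=1$, and hence, by scaling, for all $s\ge0$. By Theorem \ref{th:known}(a),(c), it is equivalent to $A\le B$.

It is also equivalent to $\M_B\subset\M_A$ (cf.\ \cite[Proposition 3.24]{Lon08}). Indeed, given $a=a^*\in\M_B$, choose $a_n=a_n^*\in\M_A$ with $a_n\Omega\to a\Omega$. Then $a_n\to a$ on the dense set $\M'\Omega$, hence in the strong resolvent sense, and so $a\in\M_A$.

The HSMI property follows from
\begin{align}\label{eq:flow}
 \Ad\Delta_{\M_A}^{-it}(\M_B)=\M_{A+e^{2\pi t}(B-A)}.
\end{align}
Finally, if $B\in\fV$ is positive, then $\M_{sB}\subset\M$ for $s\ge0$. So $B\in\fC$, and $B\in\fV_+$ by maximality.

(b) We may assume $A_i\ge0$. Then $\N=\bigvee_i\M_{A_i}\subset\M$ is a HSMI, so $\N=\M_A$ with $A\in\fC$. Let $B\in\fV_+$. For $s\ge0$, $\Ad e^{isB}$ maps each $\M_{A_i}$ into itself, and therefore $B$ is a half-sided generator for $\N$ as well as for $\M$. By Theorem \ref{th:known}(a) for both algebras, $B$ commutes with
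\[
 \Delta_\N^{it}\Delta^{-it}=e^{i(1-e^{-2\pi t})A}.
\]
Maximality gives $A\in\fV_+$, and (a) shows that $A$ is the infimum of the $A_i$.
\end{proof}

This infimum is in general different from the minimum in the joint functional calculus. For the free field it is the second quantization of a minimum of one-particle operators.

\section{Light cones on the null plane}\label{cones}

\subsection{Caps and future sets}

For a point $q$ with $q_-<0$, we call
\[
 V_q=(q+V_+)\cap\{x_-<0\}
\]
the \textbf{cap} of $q$. On the half-space $\HH=\{(\tx,z):\tx\in\RR^{D-1},\ z\ge0\}$ we define
\[
 w(\tx,z)=|\tx|^2+z^2,\qquad Q_q(\tx,z)=q_++\frac{|\tx-\tq|^2+z^2}{2|q_-|}.
\]
Regard $\RR^{D+1}$ as the hyperplane $z=0$ of a Minkowski space $\RR^{D+2}$. The future light cone of $q$ then meets the null plane $x_-=0$ of $\RR^{D+2}$ in $\{x_+>Q_q\}$. In particular, $Q_{q'}\ge Q_q$ for $q'\in V_q$. Every function $\lambda w+\ell$, with $\lambda>0$ and $\ell$ an affine function of $\tx$, equals $Q_q$ for exactly one $q$, and $q_+=\min Q_q$.

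A \textbf{future set} is a non-empty open set $G\subset\{x_-<0\}$ which contains the caps of all its points. We put
\[
 F_G=\inf_{q\in G}Q_q,\qquad \kappa_G=\inf_{q\in G}\frac1{2|q_-|}.
\]
We call $G$ \textbf{admissible} if $F_G(\tx,0)\ge-c(1+|\tx|^2)$ for some $c$. Then $F_G/(1+w)$ is bounded on $\HH$. For example, for $a\ge0$ and $c\in\RR$, minimizing $2a^2s+z^2/2s$ over $s>0$ shows that
\begin{align}\label{eq:halfspace}
 G=\{x_-<0,\ x_++2a^2x_->c\}\quad\text{has}\quad F_G=c+2az,\quad\kappa_G=0.
\end{align}

\subsection{The causal completion of a null cut}

For a continuous function $C:\RR^{D-1}\to\RR$, let $N_C=\{x_-=0,\ x_+>C(\tx)\}$. Let $G_C$ be the interior of the set $\{q:q_-<0,\ Q_q(\cdot,0)\ge C\}$. The cap of any point of the latter set is contained in $G_C$. So $G_C$ is dense in that set, and it is a future set unless it is empty.

\begin{lemma}\label{lm:geometry}
We have $N_C'=jG_{-C}$. If $C\ge-c(1+|\tx|^2)$ for some $c$, then $N_C''=G_C$.
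\end{lemma}
\begin{proof}
A point $y$ with $y_-\le0$ is causally related to points of $N_C$ with $\tx=\ty$ and large $x_+$. A point with $y_->0$ is spacelike to $N_C$ exactly when $y_+-|\tx-\ty|^2/2y_-\le C(\tx)$ for all $\tx$, that is, when $Q_{jy}(\cdot,0)\ge-C$. This proves the first claim.

Let $q\in G_C$ and $y\in jG_{-C}$. Since $G_C$ is open,
\[
 0<\min_\tx\big(Q_q(\tx,0)+Q_{jy}(\tx,0)\big)=-\frac{(q-y)^2}{2(y_--q_-)}.
\]
Hence $G_C\subset N_C''$.

Now let $x=(x_+,0,\tx)$ with $x_+<C(\tx)$. By continuity and the lower bound, we have $C\ge x_+-\lambda|\cdot-\tx|^2$ for all large $\lambda$. Thus $x$ is in the closure of $N_C'$, and every $q\in N_C''$ satisfies $(q-x)^2\le0$. Letting $x_+\to-\infty$ gives $q_-\le0$, and then $q_-<0$ because $N_C''$ is open. The inequality now reads $x_+\le Q_q(\tx,0)$. Therefore $Q_q(\cdot,0)\ge C$ for all $q$ in the open set $N_C''$.
\end{proof}

The set $G_C$ is non-empty exactly when $C$ has a quadratic upper bound. Hence $N_C''$ is different from $\emptyset$ and $\RR^{D+1}$ exactly when $|C|\le c(1+|\tx|^2)$ for some $c$. We call such a continuous $C$ \textbf{admissible}, and we call it \textbf{subquadratic} if $C(\tx)=o(|\tx|^2)$. For admissible $C$, the future set $G_C$ is admissible. Its data are
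\begin{align}\label{eq:hat}
 \hat C:=F_{G_C}=\inf\{Q_q:Q_q(\cdot,0)\ge C\},\qquad
 \kappa_C:=\kappa_{G_C}=\limsup_{|\tx|\to\infty}\frac{\max(C(\tx),0)}{|\tx|^2}.
\end{align}
We also put $\check C=-\widehat{(-C)}$.

\begin{lemma}\label{lm:hat}
For admissible $C$, the function $\hat C$ is continuous on $\HH$ and is given by \eqref{eq:variance}. In particular, $\check C(\tx,z)\le C(\tx)\le\hat C(\tx,z)$, with equalities at $z=0$.
\end{lemma}
\begin{proof}
Let $h$ be the right-hand side of \eqref{eq:variance}. Integrating $Q_q(\cdot,0)\ge C$ against $\nu$ gives $C\le h\le\hat C$. For given $\tx$ and $\varepsilon>0$, we have $C\le C(\tx)+\varepsilon+\lambda|\cdot-\tx|^2$ when $\lambda$ is large. Hence the three functions agree at $z=0$.

In the variables $(\tx,w)$, the conditions on $\nu$ are $\int\ty\,d\nu=\tx$ and $\int|\ty|^2d\nu\le w$. So $h$ is concave on $\{w\ge|\tx|^2\}$ and non-decreasing in $w$. At an interior point it is therefore continuous, and it is touched from above by a function $\lambda w+\ell$ with $\lambda\ge0$. Since $(\lambda+\varepsilon)w+\ell$ takes part in the infimum \eqref{eq:hat}, we get $\hat C=h$ at that point. Continuity at $z=0$ follows from $\hat C\ge C$ and the upper semicontinuity of $\hat C$.
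\end{proof}

For example, let $u$ be one of the transverse coordinates. The Cauchy-Schwarz and Jensen inequalities give
\begin{align}\label{eq:corner}
 \widehat{|u|}=\sqrt{u^2+z^2},\qquad \widehat{(-|u|)}=-|u|.
\end{align}
The first supremum is attained by a measure on two points with coordinates $\pm\sqrt{u^2+z^2}$. Note also that $\widehat{C+\ell}=\hat C+\ell$ for affine $\ell$.

\subsection{The generators of the cap algebras}

From now on $\M=\A(W)$. For $\ell(\tx)=a+\tb\cdot\tx$, consider the Poincar\'e transformation
\[
 g_\ell x=\big(x_++a+\tb\cdot\tx+\tfrac12|\tb|^2x_-,\ x_-,\ \tx+x_-\tb\big).
\]
On the null plane it acts as $x_+\mapsto x_++\ell(\tx)$. We have
\[
 g_\ell g_{\ell'}=g_{\ell+\ell'},\qquad \Lambda(t)g_\ell\Lambda(-t)=g_{e^t\ell},\qquad
 Q_{g_\ell q}=Q_q+\ell,\qquad Q_{\Lambda(t)q}=e^tQ_q.
\]
Thus $U(g_\ell)=e^{iA(\ell)}$, where the $A(\ell)$ are commuting scaling operators depending linearly on $\ell$. The operator $A(1)$ generates the translations in $x_+$, so it is a non-zero element of $\fC$.

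\begin{proposition}\label{pr:caps}
The map $\ell\mapsto A(\ell)$ extends to a linear map from the space of functions $\lambda w+\ell$, $\lambda\in\RR$, to commuting scaling operators, such that
\[
 \A(V_q)=\M_{A(Q_q)}\quad\text{for all } q \text{ with } q_-<0.
\]
Moreover, $A(Q)\in\fC$ whenever $Q\ge0$ on $\HH$.
\end{proposition}
\begin{proof}
Suppose that $q_+\ge0$. Then $V_q\subset W$. For $t\ge0$ the vector $\Lambda(t)q-q$ lies in $\overline{V_+}$, so $\Lambda(t)V_q=V_{\Lambda(t)q}\subset V_q$. By (HK5) and (HK6), $\A(V_q)\subset\M$ is a HSMI.

Apply this first to $q_0=(0,-\frac12,0)$, for which $Q_{q_0}=w$. We obtain $R\in\fC$ with $\A(V_{q_0})=\M_R$. Acting with a boost and then with $g_\ell$, we find
\[
 \A(V_q)=\Ad(e^{iA(\ell)}e^{i\lambda R})(\M)\qquad\text{if }Q_q=\lambda w+\ell.
\]
If $Q_q\ge0$, this is a half-sided modular subalgebra of $\M$. By Lemma \ref{lm:commute}, $A(\ell)$ then commutes with $R$, and $A(\ell)+\lambda R\in\fC$. The functions $\ell$ with $w+\ell\ge0$ span the affine functions, so $R$ commutes with every $A(\ell)$. We put $A(\lambda w+\ell)=\lambda R+A(\ell)$. The last claim follows because a non-negative function $\lambda w+\ell$ is either constant or of the form $Q_q$.
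\end{proof}

The map
\[
 v(\tx,z)=\frac{(2\tx,\ w-1)}{1+w},\qquad |v|^2=1-\frac{4z^2}{(1+w)^2},
\]
identifies the one-point compactification $\HH\cup\{\infty\}$ with the closed unit ball $\BB\subset\RR^D$. The functions $(\lambda w+\ell)/(1+w)$, with the value $\lambda$ at $\infty$, become the affine functions on $\BB$. By Proposition \ref{pr:caps}, the operators
\[
 T_0=A(1+w),\qquad T_k=A((1+w)v_k),\quad k=1,\dots,D,
\]
satisfy the hypothesis of Theorem \ref{th:calculus}. That theorem assigns an operator $T(f)$ to every real bounded Borel function $f$ on $\HH\cup\{\infty\}$, by integration against a measure whose values are commuting positive operators. We have $T(Q/(1+w))=A(Q)$.

For a Borel function $F$ on $\HH$ with $|F|\le c(1+w)$, we define
\begin{align}\label{eq:P}
 \int F\,dP=T\Big(\chi_\HH\frac F{1+w}\Big),\qquad P_\infty=T(\chi_{\{\infty\}}).
\end{align}
The total mass $P(\HH)=A(1)$ is the lightlike momentum. Null sets and the support of $P$ are defined as for a scalar measure.

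\section{Modular operator for null cuts}\label{modular}

We first treat arbitrary future sets, which need not be causally complete.

\begin{theorem}\label{th:future}
Let $\A$ satisfy (HK1)--(HK6). For an admissible future set $G$, put
\[
 A_G=\int F_G\,dP+\kappa_GP_\infty.
\]
\begin{enumerate}[(a)]
 \item We have $\A(G)=\Ad e^{iA_G}(\A(W))$. In particular, $\Omega$ is cyclic and separating for $\A(G)$, and $\log\Delta_{\A(G)}=\log\Delta+2\pi A_G$.
 \item We have $\A(G_2)\subset\A(G_1)$ if and only if $F_{G_1}\le F_{G_2}$ $P$-almost everywhere and $\kappa_{G_1}P_\infty\le\kappa_{G_2}P_\infty$. Every such inclusion is a HSMI.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $f_q=Q_q/(1+w)\in C(\BB)$ and $f_G=\inf_{q\in G}f_q$. The function $f_G$ is bounded, equals $F_G/(1+w)$ on $\HH$, and takes the value $\kappa_G$ at $\infty$. Thus $A_G=T(f_G)$. Since $C(\BB)$ is separable, $f_G$ is already the infimum of a sequence $f_{q_n}$ with $q_n\in G$. By Theorem \ref{th:calculus} and Proposition \ref{pr:caps},
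\[
 \M_{A_G}=\bigvee_n\M_{T(f_{q_n})}=\bigvee_n\A(V_{q_n})\subset\A(G).
\]
Conversely, let $O\subset G$ be a double cone with lower tip $q$. Then $q_-<0$ and $O\subset V_q$. As $q$ is a limit of points of $G$, we have $f_q\ge f_G$. Hence
\[
 \A(O)\subset\A(V_q)=\M_{T(f_q)}\subset\M_{A_G}.
\]
So $\A(G)=\M_{A_G}$, and (a) follows from \eqref{eq:modA}. Part (b) is Theorem \ref{th:calculus}(b).
\end{proof}

\begin{remark}\label{rm:unique}
The modular operators determine $P$ and $P_\infty$. Indeed, they determine $T(f_G)$ by \eqref{eq:modA}. As $G$ runs through the finite unions of caps, the functions $f_G$ span the space of differences of finite minima of affine functions on $\BB$. This space is dense in $C(\BB)$ by the lattice version of the Stone-Weierstrass theorem.
\end{remark}

We come to our main result.

\begin{theorem}\label{th:cuts}
Let $\A$ satisfy (HK1)--(HK6), and let $C$ be an admissible cut. Then $\Omega$ is cyclic and separating for $\A(N_C'')$, and
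\begin{align}\label{eq:main}
 \log\Delta_{\A(N_C'')}=\log\Delta_{\A(W)}+2\pi A_C,\qquad A_C=\int_\HH\hat C\,dP+\kappa_CP_\infty,
\end{align}
with $\hat C$ as in \eqref{eq:variance}. The last term is absent if $C$ is subquadratic. The operators $A_C$ commute with each other. For admissible $C_1\le C_2$, the inclusion
\[
 \A(N_{C_2}'')\subset\A(N_{C_1}'')
\]
is a HSMI with generator $A_{C_2}-A_{C_1}$.

If $\A$ is PCT covariant, then $\A(N_C')'=\Ad e^{-iA_{-C}}(\A(W))$. In particular, for subquadratic $C$,
\begin{align}\label{eq:dual}
 \log\Delta_{\A(N_C')'}=\log\Delta_{\A(W)}+2\pi\int_\HH\check C\,dP.
\end{align}
In this case every inclusion among the algebras $\A(N_C'')$ and $\A(N_C')'$ is a HSMI.
\end{theorem}
\begin{proof}
By Lemma \ref{lm:geometry}, $N_C''=G_C$. The first part is then Theorem \ref{th:future} combined with Lemma \ref{lm:hat}. For the second part, Lemma \ref{lm:geometry} and PCT covariance give $\A(N_C')=J\A(G_{-C})J$. For $A\in\fV$ we have $Je^{iA}J=e^{-iA}$, and so $(J\M_AJ)'=\M_{-A}$. Hence $\A(N_C')'=\M_{-A_{-C}}$, and we conclude by \eqref{eq:modA} and Proposition \ref{pr:lattice}(a).
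\end{proof}

By \eqref{eq:flow}, the modular group of $\A(N_{C_1}'')$ moves the function $\hat C_2$ to $\hat C_1+e^{2\pi t}(\hat C_2-\hat C_1)$. It thus acts by dilations of the lightlike fibres over $\HH$, although the resulting function need not be of the form $\hat C$.

\section{Depth, duality and energy bounds}\label{depth}

\subsection{The depth of a net}

A transverse translation $U(\ty)$ commutes with $\Delta$ and maps $\A(G)$ to $\A(G+\ty)$. By \eqref{eq:modA}, it conjugates $T(f_G)$ to $T(\tau_\ty f_G)$, where $\tau_\ty$ is the bounded operator on $C(\BB)$ given by
\[
 (\tau_\ty f)(\tx,z)=\frac{1+w(\tx-\ty,z)}{1+w(\tx,z)}\,f(\tx-\ty,z).
\]
By the density in Remark \ref{rm:unique}, the same holds for every $f\in C(\BB)$. Therefore the support of $P$ has the form $\RR^{D-1}\times\Sigma$, with a closed set $\Sigma\subset[0,\infty)$. This set is not empty, because $P(\HH)\ne0$. We define the \textbf{depth} of $\A$ as
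\[
 L=\sup\Sigma\in[0,\infty].
\]

The depth can be read off from the net without modular theory. We say that $\A$ has \textbf{local primitive causality} (cf.\ \cite{HS62}) if $\A(O)\subset\A(G)$ whenever $O$ is a double cone based on a ball in $\{x_0=0\}$ and $G$ is an open neighbourhood of the closed ball.

\begin{proposition}\label{pr:depth}
For $\tau\ge0$, let $S_\tau=\{x:-\tau<x_0<x_1\}$. Then $\A(W)\subset\A(S_\tau)$ if and only if $L\le\tau$. Local primitive causality implies $L=0$.
\end{proposition}
\begin{proof}
By \eqref{eq:halfspace}, $F_W=0$, $F_{S_\tau}=\sqrt2(z-\tau)$ and $\kappa_W=\kappa_{S_\tau}=0$. So the first claim follows from Theorem \ref{th:future}(b).

By continuity of the translations, $\A(W)$ is generated by the double cones with closure in $W$. Each of these lies in a double cone based on a ball with closure in $\{x_0=0,\ x_1>0\}$. This set is contained in $S_\tau$ for every $\tau>0$, which gives the second claim.
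\end{proof}

For additive nets the additional dimension has no gaps. The reason is that a gap would travel outwards as the null plane is moved to the future.

\begin{proposition}\label{pr:slab}
If $\A$ is additive, then $\Sigma=\{z\in\RR:0\le z\le L\}$.
\end{proposition}
\begin{proof}
Let $a>0$ with $a\notin\Sigma$. It suffices to show that $\Sigma$ does not meet $[a,\infty)$. Choose $r>0$ with $|z-a|\ge r$ on $\Sigma$. With $q_0=(0,-\frac12,0)$ and $t\ge0$, put
\[
 G_1^t=(q_0+V_+)\cap\{x_-<t\},\qquad G_2^t=\{x_++2a^2x_->r^2-a^2,\ x_-<t\}.
\]
After a translation by $(0,-t,0)$, these are admissible future sets, and the second has $\kappa=0$. By \eqref{eq:halfspace}, their functions satisfy
\begin{align}\label{eq:gap}
 F_1^t-F_2^t=\frac w{1+2t}-\big(r^2-a^2(1+2t)+2az\big)=\frac{|\tx|^2+(z-a(1+2t))^2}{1+2t}-r^2.
\end{align}
For $t=0$ this is non-negative on the support of $P$, so $\A(G_1^0)\subset\A(G_2^0)$. For $y\in\overline{V_+}$ with $y_-\le t$, it follows that
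\[
 \A(G_1^0+y)\subset\A(G_2^0+y)\subset\A(G_2^t).
\]
The sets $G_1^0+y$ cover $G_1^t$: for a point $q_0+x\in G_1^t$, take $y=\frac{2t}{1+2t}x$. By additivity, $\A(G_1^t)\subset\A(G_2^t)$. Theorem \ref{th:future}(b) now shows that the continuous function \eqref{eq:gap} is non-negative on the support of $P$. Hence $a(1+2t)\notin\Sigma$ for all $t\ge0$.
\end{proof}

Thus, for an additive net, the inclusions among the algebras $\A(G)$ with $F_G$ continuous and $\kappa_G=0$ depend on the model only through $L$. They are given by the ordering of the cuts $F_G$ on the null plane of the slab $\RR^{D+1}\times\{0\le z\le L\}$.

\subsection{Duality for null cuts}

We can now say exactly when the modular Hamiltonians have the form predicted by \eqref{eq:ctt}.

\begin{theorem}\label{th:duality}
Let $\A$ satisfy (HK1)--(HK6). The following are equivalent, all cuts being subquadratic.
\begin{enumerate}[(i)]
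 \item $L=0$.
 \item $\A(W\cap\{x_0>0\})=\A(W)$.
 \item The map $C\mapsto A_C$ is linear.
 \item The Markov identity $A_{C_1}+A_{C_2}=A_{\min(C_1,C_2)}+A_{\max(C_1,C_2)}$ holds for all $C_1,C_2$.
 \item $\A(N_{C_1}'')\vee\A(N_{C_2}'')=\A((N_{C_1}\cup N_{C_2})'')$ for all $C_1,C_2$.
\end{enumerate}
If $\A$ is PCT covariant, they are also equivalent to each of the following.
\begin{enumerate}[(i)]
\setcounter{enumi}{5}
 \item $\A(N_C'')=\A(N_C')'$ for all $C$.
 \item $\A(N_C'')=\A(N_C')'$ for one $C$ which is not affine.
\end{enumerate}
If $L=0$, then $\Ad e^{iA_{C_1}}(\A(N_{C_2}''))=\A(N_{C_1+C_2}'')$, and the modular groups act geometrically:
\[
 \Ad\Delta_{\A(N_{C_1}'')}^{-it}\big(\A(N_{C_2}'')\big)=\A\big(N_{C_1+e^{2\pi t}(C_2-C_1)}''\big).
\]
\end{theorem}
\begin{proof}
Since $S_0=W\cap\{x_0>0\}$, (i) and (ii) are equivalent by Proposition \ref{pr:depth}.

Assume (i). Then $\hat C=\check C=C$ almost everywhere, by Lemma \ref{lm:hat}. So $A_C=\int C\,dP$, which gives (iii). Condition (v) follows from Theorem \ref{th:calculus}(a), (vi) from Theorem \ref{th:cuts}, and the last assertions from linearity and \eqref{eq:flow}. Clearly (iii) implies (iv), and (vi) implies (vii).

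For the converse implications, let $u$ be a transverse coordinate. The function $h=\sqrt{u^2+z^2}-|u|$ is non-negative and vanishes only at $z=0$. Thus $\int h\,dP=0$ implies (i).

Assume (iv), and take $C_1=u$, $C_2=-u$. By \eqref{eq:corner}, the identity reads $0=\int h\,dP$.

Assume (v), and take $C_{1,2}=\frac12(|u|\pm u)$. Then $N_{C_1}\cup N_{C_2}=N_0$ and $\min(\hat C_1,\hat C_2)=h/2$. By Theorem \ref{th:calculus}, again $\int h\,dP=0$.

Assume (vii), and let $z\in\Sigma$ with $z>0$. The continuous functions $\hat C$ and $\check C$ agree almost everywhere, so $\hat C(\cdot,z)=\check C(\cdot,z)=C$. By \eqref{eq:variance},
\[
 \tfrac12\big(C(\tx+\ty)+C(\tx-\ty)\big)=C(\tx)\qquad\text{for all }\tx\text{ and all }|\ty|\le z.
\]
A continuous function with this property is affine, which is a contradiction.
\end{proof}

When $0<L<\infty$, duality fails by a controlled amount. If $C$ has Lipschitz constant $k$, then \eqref{eq:variance} gives $\hat C-\check C\le2kz$. For a PCT covariant net we obtain
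\[
 \A(N_{C+2kL}')'\subset\A(N_C'')\subset\A(N_C')'.
\]

\subsection{Generalized free fields}

Let $\rho\neq0$ be a tempered positive measure on the masses $m\in[0,\infty)$, and let $\A_\rho$ be the net of the corresponding scalar generalized free field. It satisfies (HK1)--(HK6), and it is additive and PCT covariant.

We use the following facts from \cite[Sections 3.2 and 3.3]{MTW22}. For every $m$, the one-particle space of mass $m$ is identified with
\[
 \fh=L^2(\RR_+,dp/p)\otimes L^2(\RR^{D-1},d\tx).
\]
Let $E_mf\in\fh$ be the vector of a real test function $f$. For a real $g\in C_0^\infty$ on the null plane, the vector $\xi_g=E_m(\delta(x_-)\partial_{x_+}g)$ exists and does not depend on $m$. The $\xi_g$ with $g$ supported above a continuous cut $C$ span the real subspace $\int^\oplus H_{U(1)}((C(\tx),\infty))\,d\tx$, where $H_{U(1)}$ is the one-particle net of the $U(1)$-current. Those with $g$ supported below the cut span its symplectic complement. Translations of a fibre act by $e^{isp}$.

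The one-particle space of $\A_\rho$ is $\fh\otimes L^2(\rho)$. The algebra $\A_\rho(G)$ is the second quantization of the closed real span $H(G)$ of the vectors $Ef=(E_mf)_m$ with $\supp f\subset G$.

For $z>0$, let $\K_z\subset L^2(\rho)$ be the closure of the set of functions
\[
 \tilde\varphi(m)=\int\varphi(\zeta)\cos(m\zeta)\,d\zeta,\qquad\varphi\in C_0^\infty((-z,z)),
\]
and let $\K_0=\{0\}$. These subspaces increase with $z$, are continuous from the left, and have dense union. They are also invariant under complex conjugation. Hence there is a positive self-adjoint operator $\sz$ on $L^2(\rho)$, commuting with complex conjugation, whose spectral subspace for $[0,z)$ is $\K_z$.

\begin{theorem}\label{th:gff}
For $\A_\rho$ we have $\int F\,dP=\mathrm{d}\Gamma(p\,F(\tx,\sz))$ and $P_\infty=0$. On the one-particle space, every admissible cut satisfies
\[
 \log\Delta_{H(N_C'')}=\log\Delta_{H(W)}+2\pi p\,\hat C(\tx,\sz).
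\]
The depth is the exponential type of $\rho$, that is, $L=\inf\{z>0:\K_z=L^2(\rho)\}$. Every $L\in[0,\infty]$ occurs.
\end{theorem}
\begin{proof}
Represent $\sz$ as a multiplication operator by a unitary which preserves real functions. For a Borel function $F$ on $\HH$, let $K(F)$ be the real direct integral with fibres $H_{U(1)}((F(\tx,\sz),\infty))$. Thus $K(F)=e^{ipF(\tx,\sz)}K(0)$. Symplectic complements and countable spans of such subspaces are computed fibre by fibre \cite[Lemma 3.1]{MTW22}. Letting $z$ run through the non-negative rationals, we see that
\begin{itemize}
 \item $K(w)$ is spanned by the $\xi_g\otimes k$ with $k\in\K_z$ real and $\supp g\subset\{x_+>|\tx|^2+z^2\}$;
 \item $K(w)'$ is spanned by the $\xi_g\otimes k$ with $k\in\K_z^\perp$ real and $\supp g\subset\{x_+<|\tx|^2+z^2\}$.
\end{itemize}
We claim that $H(V_{q_0})=K(w)$ for $q_0=(0,-\frac12,0)$. Note that $(y-q_0)^2=y_+-|\ty|^2$ for $y$ on the null plane.

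Let $\supp f\subset V_{q_0}$, and let $\xi_g\otimes k$ be a vector of the second kind. The function $\sigma(m)=\mathrm{Im}\langle E_mf,\xi_g\rangle$ is a smeared commutator function of mass $m$, and it decreases rapidly in $m$. The commutator function of mass $m$ is the cosine transform, in the additional coordinate $\zeta$, of the massless commutator function in $D+2$ dimensions. Hence $\sigma=\tilde\varphi$ with $\varphi$ smooth, and every $\zeta\in\supp\varphi$ satisfies $\zeta^2\le(y-x)^2$ for some $x\in\supp f$ and $y\in\supp g$. The causal vector $y-x$ is future directed, since $y_->x_-$. Therefore
\[
 \zeta^2\le(y-x)^2\le(y-q_0)^2<z^2.
\]
So $\sigma\in\K_z$ and $\mathrm{Im}\langle Ef,\xi_g\otimes k\rangle=\int\sigma k\,d\rho=0$. This proves $H(V_{q_0})\subset K(w)$.

Conversely, let $\eta\in H(V_{q_0})'$. Following Dyson \cite{Dys58}, define a distribution $\psi$ on $\RR^{D+2}$ by $\psi(f\otimes\varphi)=\mathrm{Im}\langle\eta,\tilde\varphi\,Ef\rangle$ for real $f,\varphi$. It solves the wave equation. It is a smooth even function of $\zeta$ with values in the distributions in $x$, and its Cauchy data vanish on the convex timelike set $V_{q_0}\times\{0\}$. By Holmgren's theorem, $\psi$ vanishes near this set. Every characteristic hyperplane which meets a double cone also meets its axis. So $\psi$ vanishes in each double cone of $\RR^{D+2}$ with tips in $V_{q_0}\times\{0\}$ (see \cite[Theorems 8.6.5 and 8.6.8]{Hor90} for these two steps). Moving the lower tip towards $q_0$ and the upper tip to $x_+=\infty$, we find that $\psi$ vanishes on
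\[
 \{(x,\zeta):x\in V_{q_0},\ \zeta^2<(x-q_0)^2\}.
\]
Now let $\supp g\subset\{x_+>|\tx|^2+z^2\}$ and $\supp\varphi\subset(-z,z)$. Put $f_n=\delta_n(x_-)\partial_{x_+}g$, where $\delta_n\geq0$ is an approximate delta function supported in $(-\frac1n,0)$. Then $\psi(f_n\otimes\varphi)=0$ for large $n$, while $\tilde\varphi\,Ef_n\to\xi_g\otimes\tilde\varphi$ by dominated convergence. Hence $\eta\in K(w)'$, and the claim is proved.

The boosts and the $g_\ell$ act geometrically on the vectors $\xi_g$ and trivially on $L^2(\rho)$. Thus $H(V_q)=K(Q_q)$ for all $q$. Taking spans as in the proof of Theorem \ref{th:future} gives $H(G)=K(F_G)$ for every admissible future set, and in particular $H(W)=K(0)$. This yields the one-particle formula, and also $A_G=\mathrm{d}\Gamma(pF_G(\tx,\sz))$. Remark \ref{rm:unique} then identifies $P$ and $P_\infty$. The set $\Sigma$ is the spectrum of $\sz$, which gives the formula for $L$.

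If $\rho$ is a point mass, then $L=0$. If $\rho$ is the Lebesgue measure, the cosine transform identifies $\K_z$ with $L^2(0,z)\subset L^2(\RR_+)$, so $L=\infty$. Finally, let $a>0$ and let $\rho$ be the counting measure on the masses $m_n=(n+\frac12)\pi/a$, $n\ge0$. The functions $\cos(m_n\zeta)$ form an orthogonal basis of $L^2(0,a)$ with equal norms. So for $z\le a$ the space $\K_z$ corresponds to $L^2(0,z)\subset L^2(0,a)$, and $L=a$.
\end{proof}

For a single mass we have $\sz=0$, and we recover the formula of \cite[Theorem 4.3]{MTW22} for the causal completions. The last family of examples has a mass gap, and it violates every condition of Theorem \ref{th:duality}. So the coordinate $z$ cannot be removed from \eqref{eq:main}.

\subsection{The QNEC}

Let $\M_{B_1}\subset\M_{B_0}$ be one of our HSMIs, and let $B_t=(1-t)B_0+tB_1$. For a unit vector $\Psi$, the abstract QNEC for this inclusion is the convexity of the relative entropy $t\mapsto S_{\M_{B_t}}(\Psi\|\Omega)$. It is proved under finiteness assumptions in \cite{CF20,HL25}; see \cite{Fau26} for the removal of such assumptions. If $L>0$, the intermediate algebras $\M_{B_t}$ need not belong to intermediate cuts. For the commutants $\A(N_C')'$, however, the discrepancy has the favourable sign.

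\begin{corollary}
Let $\A$ be PCT covariant, of any depth. Let $C_0\le C_1$ be subquadratic, and put $C_t=(1-t)C_0+tC_1$ and $S(t)=S_{\A(N_{C_t}')'}(\Psi\|\Omega)$. If $\Psi$ satisfies the abstract QNEC for the HSMI $\A(N_{C_1}')'\subset\A(N_{C_0}')'$, then
\[
 S(t)\le(1-t)S(0)+tS(1),\qquad0\le t\le1.
\]
\end{corollary}
\begin{proof}
Here $B_i=\int\check C_i\,dP$ for $i=0,1$. By \eqref{eq:variance}, $\check C$ is an infimum of linear functionals of $C$, so $\check C_t\ge(1-t)\check C_0+t\check C_1$. Hence $\A(N_{C_t}')'\subset\M_{B_t}$, and monotonicity of the relative entropy gives $S(t)\le S_{\M_{B_t}}(\Psi\|\Omega)$.
\end{proof}

\section{The horizon of de Sitter space}\label{desitter}

The method does not require the translations along the horizon to be isometries. We illustrate this on de Sitter space $\{X\in\RR^{D+2}:2X_+X_--|\mathbf X|^2=-1\}$, with the static patch $W=\{X_+>0,\ X_-<0\}$ and its boosts $\Lambda(t)$. Let $\A$ be an isotonous net on the double cones, covariant under a continuous unitary representation $U$ of $\mathrm{SO}_0(1,D+1)$. Assume that an invariant vector $\Omega$ is cyclic for the local algebras and separating for $\M=\A(W)$, and that $\Delta^{-it}=U(\Lambda(2\pi t))$ (cf.\ \cite{BB99}).

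On the region $X_-<0$ we use the coordinates $\eta=1/|X_-|>0$ and $\ty=-\eta\mathbf X\in\RR^D$. Then
\[
 (X-X')^2=\frac{(\eta-\eta')^2-|\ty-\ty'|^2}{\eta\eta'},\qquad X_+=\frac{\eta^2-|\ty|^2}{2\eta}.
\]
So $W=\{\eta>|\ty|\}$, the boosts dilate $(\eta,\ty)$, and the translations of $\ty$ are isometries. The horizon $X_-=0$ consists of the points $(X_+,0,\mathbf n)$ with $\mathbf n\in S^{D-1}$. The future of $(\eta,\ty)$ meets it in $\{X_+>\eta+\ty\cdot\mathbf n\}$. For a continuous function $C$ on $S^{D-1}$, the region determined by the cut is therefore
\[
 G_C=\{(\eta,\ty):\eta>0,\ \eta+\ty\cdot\mathbf n>C(\mathbf n)\text{ for all }\mathbf n\}.
\]
We put $\hat C(v)=\inf_{G_C}(\eta+\ty\cdot v)$ for $v\in\BB$.

\begin{theorem}\label{th:ds}
There is a measure $T$ on $\BB$, whose values are commuting positive operators, such that for every continuous $C$
\[
 \log\Delta_{\A(G_C)}=\log\Delta_{\A(W)}+2\pi\,T(\hat C).
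\]
For $C_1\le C_2$, the inclusion $\A(G_{C_2})\subset\A(G_{C_1})$ is a HSMI. The map $C\mapsto T(\hat C)$ is linear if and only if $\A(W\cap\{X_0>0\})=\A(W)$.
\end{theorem}
\begin{proof}
Let $V_{\eta,\ty}=\{(\eta',\ty'):\eta'-\eta>|\ty'-\ty|\}$. If $|\ty|\le\eta$, this set lies in $W$ and is mapped into itself by $\Lambda(t)$ for $t\ge0$. So $\A(V_{\eta,\ty})\subset\M$ is a HSMI. Let $T_0\in\fC$ be the generator for $V_{1,0}$, and let $e^{i\ty\cdot\mathbf T}$ implement the translations of $\ty$. By covariance,
\[
 \A(V_{\eta,\ty})=\Ad(e^{i\ty\cdot\mathbf T}e^{i\eta T_0})(\M).
\]
By Lemma \ref{lm:commute}, the operators $T_0,\mathbf T$ satisfy the hypothesis of Theorem \ref{th:calculus}. Let $G$ be an open union of sets $V_{\eta,\ty}$ for which $f_G(v)=\inf_G(\eta+\ty\cdot v)$ is bounded. The proof of Theorem \ref{th:future} gives $\A(G)=\M_{T(f_G)}$. Taking $G=G_C$, we obtain the first two claims.

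The set $W\cap\{X_0>0\}$ is $\{\eta>0,\ \eta^2-|\ty|^2>2\}$, and it has $f_G(v)=\sqrt{2(1-|v|^2)}$. It therefore generates $\A(W)$ exactly when $T$ is carried by the sphere. On the sphere $\hat C=C$, because $C(\mathbf n')<C(\mathbf n)+\varepsilon+\lambda(1-\mathbf n\cdot\mathbf n')$ for large $\lambda$. So in that case the map is linear. Conversely, the constant cuts $1$ and $-1$ have $\hat C=1$ and $\hat C=-|v|$, and linearity forces $T(1-|v|)=0$.
\end{proof}

\section{Concluding remarks}\label{concluding}

\begin{itemize}
 \item Locality enters the proof of \eqref{eq:main} only through the fact that $\Omega$ is separating for $\A(W)$. The formula and the HSMI property therefore hold for nets with Fermi fields as well.
 \item For a dilation covariant net, Proposition \ref{pr:depth} shows that $L$ is $0$ or $\infty$.
 \item If $L=0$, the positive measure $P(d\tx)$ takes the place of $d\tx\int dx_+T_{++}$ in \eqref{eq:ctt}. We have not assumed that a stress-energy tensor exists, and we have not identified $P$ with its integral in models which have one.
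 \item We do not know whether Haag duality for double cones implies $L=0$. Nor do we know whether $P_\infty$ always vanishes. It does so for the generalized free fields, and it never contributes for subquadratic cuts.
\end{itemize}

\appendix
\section{Functional calculus for half-sided generators}\label{appendix}

We use the notation of Section \ref{sec:lattice}. As before, $\BB$ is the closed unit ball of $\RR^D$, with coordinates $v_k$. All functions are real.

\begin{theorem}\label{th:calculus}
Let $T_0,\dots,T_D$ be commuting self-adjoint operators with $T_0+\sum_kb_kT_k\in\fC$ for all $|b|\le1$, and choose $\fV_+$ to contain these operators. There is a Borel measure $B$ on $\BB$, whose values are bounded positive operators commuting with each other and with $\fV$, such that the following holds. The formula
\[
 T(f)=T_0\int f\,dB
\]
defines a linear map from the bounded Borel functions to $\fV$, with $T(1)=T_0$ and $T(v_k)=T_k$. The map $f\mapsto e^{iT(f)}$ sends bounded pointwise convergent sequences to strongly convergent ones. Moreover:
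\begin{enumerate}[(a)]
 \item If the sequence $f_n$ is uniformly bounded below, then $\M_{T(\inf_nf_n)}=\bigvee_n\M_{T(f_n)}$.
 \item We have $\M_{T(g)}\subset\M_{T(f)}$ if and only if $f\le g$ almost everywhere. The inclusion is then a HSMI.
\end{enumerate}
\end{theorem}
\begin{proof}
We may assume $T_0\ne0$. The elements $A\in\fV$ with $-cT_0\le A\le cT_0$ for some $c$ form a Dedekind complete vector lattice with order unit $T_0$. By Kakutani's representation theorem \cite[Section II.7]{Sch74}, it is isomorphic as a vector lattice to $C(Y)$ for a compact space $Y$, with $T_0$ corresponding to $1$. Let $t_k\in C(Y)$ correspond to $T_k$. The hypothesis says that $t=(t_1,\dots,t_D)$ maps $Y$ into $\BB$. For $f\in C(\BB)$, let $T(f)$ correspond to $f\circ t$. This map is linear and preserves finite infima.

We have $-\|f\|_\infty T_0\le T(f)\le\|f\|_\infty T_0$, and these operators commute. So $T(f)=T_0B(f)$ for a unique bounded operator $B(f)$ which vanishes on $\ker T_0$ and lies in the abelian von Neumann algebra generated by $\fV$. The map $f\mapsto B(f)$ is linear and positive. By the Riesz-Markov theorem it is given by a measure $B$ with values in the same algebra. This defines $T(f)$ for bounded Borel $f$.

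If $f_n\to f$ boundedly and pointwise, then $B(|f_n-f|)\to0$ weakly, and hence strongly. Since the algebra is abelian, $B(f_n)\to B(f)$ strongly. Restricting to bounded spectral subspaces of $T_0$, we see that $e^{iT(f_n)}\to e^{iT(f)}$ strongly.

Suppose that $f_n\downarrow f$ boundedly and $T(f_n)\in\fV$. Adding a constant, we may assume $f\ge0$. Then $T(f_n)\in\fV_+$, and the strong convergence of the groups shows that $T(f)\in\fC$. By maximality, $T(f)\in\fV_+$. If $A\in\fV$ satisfies $A\le T(f_n)$ for all $n$, then $A\le T(f)$, as one checks on the joint bounded spectral subspaces of $A$ and $T_0$. So $T(f)$ is the infimum of the $T(f_n)$ in $\fV$. Changing signs gives the corresponding statement for increasing sequences.

By the monotone class theorem, $T(f)\in\fV$ for all bounded Borel $f$. In a vector lattice, the operation $\wedge$ commutes with monotone order limits in each variable. Two further applications of the monotone class theorem therefore give
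\[
 T(\min(f,g))=T(f)\wedge T(g)
\]
for all bounded Borel $f,g$. Thus $T$ preserves countable infima, and (a) follows from Proposition \ref{pr:lattice}(b).

Finally, $T(f)\le T(g)$ if and only if $T(f-\min(f,g))=0$. This means that $f\le g$ almost everywhere. So (b) follows from Proposition \ref{pr:lattice}(a).
\end{proof}

\end{document}
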